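\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[mathscr]{eucal}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{probs}[thm]{Problems}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cc}[1]{{\mathscr #1}}
\newcommand{\alg}[1]{{\bf #1}}
\DeclareMathOperator{\csp}{CSP}

\title[Bounded width in almost linear time]{Constraint satisfaction problems of bounded width can be solved in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite relational structure, $\bb{D}$, has bounded width if $\csp(\bb{D})$ can be decided by checking local consistency. The fastest general algorithm previously available for these problems takes quadratic time on sparse instances. We show that each of them can be solved deterministically in time $m^{1+o(1)}$, where $m$ is the size of the instance. The algorithm finds a solution when there is one, and it can keep track of satisfiability while the constraints arrive one at a time. Every other finite structure has a CSP at least as hard, under linear time reductions, as solving linear equations over some prime field. Hence, unless such equations can be solved in almost linear time, bounded width characterizes the CSPs that can be. The proof shows that one infinite structure, built from the order of the rationals, pp-constructs precisely the finite structures of bounded width.
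\end{abstract}

\maketitle

\section{Introduction}

Some of the oldest efficient algorithms in computer science assign values to variables subject to constraints. Satisfiability of $2$-CNF formulas can be decided in linear time \cite{apt,eis}, and so can satisfiability of Horn formulas \cite{dg}. Linear equations over a finite field can be solved by Gaussian elimination, but no method close to linear time is known for them, even when each equation has three variables. All three problems have the form $\csp(\bb{D})$: a finite relational structure, $\bb{D}$, is fixed, and we ask whether a given list of constraints using its relations can be satisfied.

Feder and Vardi \cite{fv} conjectured that each such problem is in ${\bf P}$ or is ${\bf NP}$-complete. The algebraic approach of \cite{bjk} translated this into a question about finite algebras, and for a decade the main difficulty was to combine local consistency checking with generalizations of Gaussian elimination. Payne \cite{payne} did so for certain algebras having a $2$-semilattice as a quotient, and asked whether joins and Maltsev products of tractable varieties are always tractable. See \cite{mmmp} for related work of the same period. Bulatov \cite{bulatov} and Zhuk \cite{zhuk} have since proved the conjecture, which answers these questions. Their theorem separates polynomial time from ${\bf NP}$-completeness. It leaves open which problems share the efficiency of $2$-SAT and Horn-SAT.

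The natural candidates are the problems of \emph{bounded width}, those solved by local consistency alone. They were characterized in \cite{lz,bk}, and they include the $2$-semilattice problems of \cite{bulatov2} on which Payne's algorithm is built. The running times known for them have improved as weaker kinds of consistency were shown to suffice. Barto \cite{barto} proved that $(2,3)$-minimality is always enough, which gives cubic time. Kozik \cite{kozik} proved that singleton arc consistency is enough. By \cite{bd}, this gives time $O(nm)$ for an instance of size $m$ with $n$ variables, and we know of no better general bound. In Section~\ref{remarks} we recall why these forms of consistency are unlikely to be enforceable in close to linear time.

We say that an algorithm runs in \emph{almost linear time} if it takes time $m^{1+o(1)}$ on inputs of size $m$. Our main result is the following.

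\begin{thm}\label{mainthm}
Let $\bb{D}$ be a finite relational structure of finite type that has bounded width.
\begin{enumerate}
\item There is a deterministic algorithm which, in almost linear time, finds a solution to an instance of $\csp(\bb{D})$ or reports that there is none.
\item If the instance is revealed one constraint at a time, then satisfiability can be reported after every constraint, deterministically and in almost linear total time.
\end{enumerate}
\end{thm}

The algorithm reduces all of these problems to a single one. Let
$$\bb{O}=(\bb{Q};\leq,\neq,H),\qquad H=\{(x,y,u,v)\in\bb{Q}^4: x=y\Rightarrow u\leq v\}.$$
These relations belong to the ORD-Horn class of Nebel and B\"urckert \cite{nb}. The notion of pp-construction, which formalizes reduction by gadgets, is recalled in Section~\ref{cspsection}.

\begin{thm}\label{orderthm}
A finite relational structure of finite type has bounded width if and only if it is pp-constructible from $\bb{O}$.
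\end{thm}

To describe the limits of Theorem~\ref{mainthm}, consider the following hypothesis.
\begin{enumerate}
\item[(L)] There is no prime, $p$, for which the solvability of linear equations modulo $p$ can be decided in time almost linear in the number of nonzero coefficients.
\end{enumerate}
The standard algorithm for sparse systems takes roughly quadratic time \cite{wiedemann}. If (L) failed, then dense $n\times n$ systems over some prime field could be decided in time $n^{2+o(1)}$.

\begin{cor}\label{maincor}
Assume \textup{(L)}.
\begin{enumerate}
\item For a finite structure, $\bb{D}$, of finite type, $\csp(\bb{D})$ can be decided in almost linear time if and only if $\bb{D}$ has bounded width.
\item If $\cc{A}$ and $\cc{B}$ are similar idempotent varieties whose finite members are tractable in almost linear time, then so are the finite members of $\cc{A}\vee\cc{B}$ and of $\cc{A}\circ\cc{B}$.
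\end{enumerate}
\end{cor}

Part (2) is the analogue, for almost linear time, of the last problem in \cite{payne}. Theorems~\ref{mainthm} and~\ref{orderthm} do not depend on (L). We do not determine the running time of the tractable problems of unbounded width. For those we have only the conditional lower bound.

The proof uses two substantial published results: Kozik's theorem on $jpq$-consistency \cite{kozik}, and the algorithm of Chen, Kyng, Liu, Meierhans and Probst Gutenberg \cite{cklmp} for maintaining strongly connected components. The link between them is a numerical ranking of the subsets of each domain. Certifying consistency by weights on subsets is an idea from the rounding of semidefinite programs \cite{bkrobust,dkkmmo}, and Brady's ``vague solutions'' \cite{brady} replace the weights by preorders. Our contribution is to describe a ranking, \emph{including the choice of the values that survive}, by a linear number of Horn conditions on an order, and to turn this description into an algorithm. The use of strong components follows the $2$-SAT algorithm of \cite{apt}. The passage from decision to search adapts the parallel exploration of branches in \cite{eis}.

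Sections~\ref{algebrasection} and~\ref{cspsection} collect definitions and known results. Section~\ref{rankingsection} introduces rankings, and Section~\ref{ordersection} gives the algorithm for $\csp(\bb{O})$. The two theorems and the corollary are proved in Sections~\ref{mainsection}, \ref{ppsection} and~\ref{corsection}.

\section{Algebra}\label{algebrasection}

An algebra, $\alg{A}$, is a nonempty set, $A$, with a family of operations. It is idempotent if $f(a,\dots,a)=a$ for each operation, $f$, and each $a\in A$. A subuniverse is a subset closed under the operations. The subuniverse generated by a set, $K$, consists of the elements $t(a_1,\dots,a_n)$ with $t$ a term operation and $a_1,\dots,a_n\in K$. In an idempotent algebra, every class of a congruence is a subuniverse.

A variety is a class of similar algebras closed under products, subalgebras and homomorphic images. We write $V(\alg{A})$ for the variety generated by $\alg{A}$, and $\cc{A}\vee\cc{B}$ for the variety generated by two similar varieties. When $\cc{A}$ and $\cc{B}$ are idempotent, their Maltsev product, $\cc{A}\circ\cc{B}$, consists of the algebras having a congruence whose classes are in $\cc{A}$ and whose quotient is in $\cc{B}$. This class is closed under subalgebras.

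A variety is congruence meet semidistributive, or $\mathrm{SD}(\wedge)$, if the congruences of each of its members satisfy
$$\alpha\wedge\beta=\alpha\wedge\gamma\ \Rightarrow\ \alpha\wedge\beta=\alpha\wedge(\beta\vee\gamma).$$
An idempotent algebra is strictly simple if it has at least two elements, is simple, and has no proper subuniverse with more than one element. The next lemma is a consequence of \cite[Proposition~3.1]{valeriote}. It will be needed only for Corollary~\ref{maincor}~(2).

\begin{lem}\label{factors}
Let $\alg{D}$ be a finite idempotent algebra. Then $V(\alg{D})$ is $\mathrm{SD}(\wedge)$ if and only if $V(\alg{S})$ is $\mathrm{SD}(\wedge)$ for every strictly simple homomorphic image, $\alg{S}$, of a subalgebra of $\alg{D}$.
\end{lem}

\section{Constraint satisfaction problems}\label{cspsection}

\subsection{Instances and reductions}
All relational structures in this paper have finitely many relations.

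\begin{dfn}
An instance of $\csp(\bb{D})$ is a pair $\cc{I}=(X,\cc{C})$, where $X$ is a finite set of variables and $\cc{C}$ is a finite set of constraints. A constraint is a pair $((x_1,\dots,x_r),R)$ with $x_i\in X$ and $R$ an $r$-ary relation of $\bb{D}$. A solution is a map $s:X\to D$ such that $(s(x_1),\dots,s(x_r))\in R$ for each constraint. The size of $\cc{I}$ is $|X|+|\cc{C}|$.
\end{dfn}

Running times refer to a random access machine with words of logarithmic length, and constants may depend on $\bb{D}$. In the \emph{online} version of the problem, variables and constraints are presented one at a time. The algorithm must say whether the current instance has a solution before it sees the next item.

The structure $\bb{D}$ has bounded width if the class of instances with no solution is definable in Datalog. The polymorphism algebra of $\bb{D}$ has universe $D$ and all operations that preserve the relations of $\bb{D}$. A finite structure has a core, $\bb{E}$, which is a smallest substructure admitting a homomorphism from $\bb{D}$. An instance has a solution in $\bb{D}$ exactly when it has one in $\bb{E}$. We write $\bb{E}^{\mathrm c}$ for $\bb{E}$ with all one element unary relations added.

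A relation is pp-definable in a structure if it can be defined using the relations of the structure, equality, conjunction and existential quantification. A pp-power of $\bb{A}$ is a structure with universe $A^k$ whose relations, regarded as relations on $A$, are pp-definable in $\bb{A}$. Following \cite{bop}, $\bb{A}$ pp-constructs $\bb{B}$ if there are homomorphisms in both directions between $\bb{B}$ and some pp-power of $\bb{A}$. In that case $\csp(\bb{B})$ reduces to $\csp(\bb{A})$ in linear time. Indeed, we replace each variable by $k$ variables and each constraint by a copy of its definition, and then contract the connected components of the graph of equalities.

For a prime, $p$, let $\bb{L}_p=(\bb{Z}_p;\{(x,y,z):x+y=z\},\{1\})$. The following is the characterization of bounded width from \cite{lz,bk}. See \cite{bkw} for an account of the different formulations.

\begin{thm}\label{widththm}
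Let $\bb{D}$ be a finite structure with core $\bb{E}$. The following are equivalent.
\begin{enumerate}
\item $\bb{D}$ has bounded width.
\item The polymorphism algebra of $\bb{E}^{\mathrm c}$ generates an $\mathrm{SD}(\wedge)$ variety.
\item $\bb{D}$ does not pp-construct $\bb{L}_p$ for any prime, $p$.
\end{enumerate}
\end{thm}

For a finite idempotent algebra, $\alg{D}$, let $\csp(\alg{D},r)$ be the CSP of the structure whose relations are the subuniverses of $\alg{D}^k$ for $k\leq r$. By \cite{lz,bk}, these structures have bounded width for all $r$ exactly when $V(\alg{D})$ is $\mathrm{SD}(\wedge)$. We call $\alg{D}$ \emph{tractable in almost linear time} if each $\csp(\alg{D},r)$ can be decided in almost linear time.

\subsection{$jpq$-consistency}
It is convenient to treat variables and constraints alike. The \emph{sites} of an instance $\cc{I}=(X,\cc{C})$ over a finite structure, $\bb{D}$, are the members of the disjoint union of $X$ and $\cc{C}$. Each site, $v$, has a set of values, $A_v$. For a variable it is $D$, and for a constraint $C=((x_1,\dots,x_r),R)$ it is $R$. For each $i\leq r$ there is a \emph{link} between $C$ and $x_i$, which carries the $i$-th projection $\pi:A_C\to A_{x_i}$. A variable that is repeated in $C$ has several links to $C$.

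\begin{dfn}
A \emph{system} for $\cc{I}$ is a family of nonempty sets $P_v\subseteq A_v$ such that $\pi(P_C)=P_x$ for each link $\pi:A_C\to A_x$. A \emph{pattern} is a walk, possibly of length zero, in the graph of sites and links. It is closed at $v$ if it begins and ends at $v$. A \emph{realization} of a pattern in a system chooses a member of $P_w$ for each visit to a site, $w$, so that the two choices at the ends of each traversed link are related by its projection.
\end{dfn}

If $p$ is a pattern beginning at $v$ and $S\subseteq P_v$, then $S+p$ denotes the set of final values of those realizations of $p$ that begin in $S$. Thus one step from $C$ to $x$ takes $S$ to $\pi(S)$, and one step from $x$ to $C$ takes $S$ to $\pi^{-1}(S)\cap P_C$. Concatenation of patterns is written $p+q$, and $jp$ stands for $j$ copies of a closed pattern, $p$.

The next theorem is the main result of \cite{kozik}, applied to the binary instance whose variables are the sites and whose constraints are the graphs of the maps $\pi:P_C\to P_x$.

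\begin{thm}[Kozik \cite{kozik}]\label{kozikthm}
Let $\alg{D}$ be a finite idempotent algebra with $V(\alg{D})$ being $\mathrm{SD}(\wedge)$, and let $\cc{I}$ be an instance whose relations are subuniverses of powers of $\alg{D}$. Suppose $(P_v)$ is a system for $\cc{I}$ consisting of subuniverses, and suppose that for every site, $v$, every $a\in P_v$, and all patterns $p$ and $q$ closed at $v$, there is $j\geq0$ such that
$$a\in\{a\}+j(p+q)+p.$$
Then $\cc{I}$ has a solution.
\end{thm}

We will need a version that does not mention subuniverses or the exponent $j$.

\begin{lem}\label{closurelem}
Let $\alg{D}$ and $\cc{I}$ be as in Theorem~\ref{kozikthm}. Suppose $(K_v)$ is a system for $\cc{I}$ such that, whenever $S\subseteq K_v$ and $p,q$ are closed at $v$,
\begin{equation}\label{closure}
S+p+q\subseteq S\quad\Longrightarrow\quad S+p=S.
\end{equation}
Then $\cc{I}$ has a solution.
\end{lem}

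\begin{proof}
Let $P_v$ be the subuniverse generated by $K_v$. Each $A_v$ is a subuniverse and each projection is a homomorphism, so $(P_v)$ is a system. Fix $v$ and patterns $p,q$ closed at $v$, and put $r=p+q$. Until the last paragraph of the proof, realizations are taken in $(K_v)$.

For $a\in K_v$, the set $S=\bigcup_{i\geq0}(\{a\}+ir)$ satisfies $S+r\subseteq S$.Applying \eqref{closure} to $r$ and the pattern of length zero gives $S+r=S$. Since $a\in S$, we get $a\in\{a\}+\ell_a r$ for some $\ell_a\geq1$. If $\ell$ is the product of the $\ell_a$, then
\begin{equation}\label{loops}
a\in\{a\}+\ell r\qquad\text{for all }a\in K_v.
\end{equation}

Now let $T=\bigcup_{i\geq0}(\{a\}+i\ell r)$. The pattern $\ell r$ is the concatenation of $p$ and $q+(\ell-1)r$, and $T+\ell r\subseteq T$. Hence $T+p=T$ by \eqref{closure}. Since $a\in T$, there is $i_a\geq0$ with $a\in\{a\}+i_a\ell r+p$. By \eqref{loops}, we may increase $i_a$ as we like. Therefore a single $j$ has the property that, for every $a\in K_v$, the pattern $jr+p$ has a realization from $a$ to $a$.

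Finally, any $b\in P_v$ equals $t(a_1,\dots,a_n)$ for a term operation, $t$, and some $a_1,\dots,a_n\in K_v$. Apply $t$, position by position, to the realizations just found for $a_1,\dots,a_n$. The result is a realization of $jr+p$ in $(P_v)$ from $b$ to $b$. Theorem~\ref{kozikthm} now applies.
\end{proof}

\section{Rankings}\label{rankingsection}

A \emph{literal} of an instance is a pair $(v,S)$, where $v$ is a site and $S\subseteq A_v$. It should be read as the assertion that the value at $v$ lies in $S$. A ranking assigns a number to each literal so that weaker assertions get numbers at least as large. If two literals at one site get the same number, then the values on which they differ must be ignored at that site.

\begin{dfn}\label{rankingdfn}
A \emph{ranking} of $\cc{I}$ is a function, $\nu$, from literals to $\bb{Q}$ that satisfies the following for every site, $v$.
\begin{enumerate}
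\item[(R1)] If $S\subseteq T\subseteq A_v$, then $\nu(v,S)\leq\nu(v,T)$.
\item[(R2)] If $\pi:A_C\to A_x$ is a link and $S\subseteq A_x$, then $\nu(C,\pi^{-1}(S))=\nu(x,S)$.
\item[(R3)] If $S,S',T\subseteq A_v$ and $a\in S\setminus S'$, then
$$\nu(v,S)=\nu(v,S')\ \Rightarrow\ \nu(v,T\cup\{a\})\leq\nu(v,T).$$
\item[(R4)] $\nu(v,\varnothing)\neq\nu(v,A_v)$.
\end{enumerate}
\end{dfn}

Each of these conditions is a constraint of $\bb{O}$, or a pair of them in the case of (R2). So the rankings of $\cc{I}$ are the solutions to an instance of $\csp(\bb{O})$ whose variables are the literals. We call this instance $\cc{I}^*$. Each site of $\cc{I}$ contributes a bounded number of variables and constraints to $\cc{I}^*$, and these can be written down as soon as the site is presented.

\begin{lem}\label{indicator}
If $\cc{I}$ has a solution, then it has a ranking.
\end{lem}

\begin{proof}
Extend a solution, $s$, to the sites by letting $s(C)$ be the tuple of values of the variables of $C$. Put $\nu(v,S)=1$ if $s(v)\in S$, and $\nu(v,S)=0$ otherwise. Conditions (R1), (R2) and (R4) are immediate. In (R3), the hypothesis says that $s(v)$ belongs to both or neither of $S$ and $S'$. Hence $s(v)\neq a$, and the two sides of the conclusion are equal.
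\end{proof}

For a ranking, $\nu$, define the set of surviving values at $v$ by
$$K_v=\{a\in A_v:\nu(v,\{a\})\neq\nu(v,\varnothing)\}.$$

\begin{lem}\label{support}
For $S,S'\subseteq A_v$, we have $\nu(v,S)=\nu(v,S')$ if and only if $S\cap K_v=S'\cap K_v$.
\end{lem}

\begin{proof}
Suppose $a\notin K_v$. Apply (R3) with $\{a\}$ and $\varnothing$ in the places of $S$ and $S'$. Together with (R1), this gives $\nu(v,T\cup\{a\})=\nu(v,T)$ for all $T$. Removing such elements one at a time, we get $\nu(v,S)=\nu(v,S\cap K_v)$ for every $S$. This proves one direction.

Conversely, suppose $\nu(v,S)=\nu(v,S')$ and $a$ belongs to exactly one of $S$ and $S'$. By (R3) with $T=\varnothing$ and by (R1), we have $\nu(v,\{a\})=\nu(v,\varnothing)$. So $a\notin K_v$.
\end{proof}

\begin{lem}\label{rankingsystem}
The family $(K_v)$ is a system for $\cc{I}$ that satisfies \eqref{closure}.
\end{lem}

\begin{proof}
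By (R4) and Lemma~\ref{support}, each $K_v$ is nonempty. Let $\pi:A_C\to A_x$ be a link and $a\in A_x$. By (R2), $a\in K_x$ exactly when $\nu(C,\pi^{-1}(\{a\}))\neq\nu(C,\varnothing)$. By Lemma~\ref{support}, this holds exactly when $\pi^{-1}(\{a\})$ meets $K_C$. Hence $\pi(K_C)=K_x$, and $(K_v)$ is a system.

We next check that a step along a link never lowers the rank. For $S\subseteq K_x$, Lemma~\ref{support} and (R2) give
$$\nu(C,\pi^{-1}(S)\cap K_C)=\nu(C,\pi^{-1}(S))=\nu(x,S).$$
For $S\subseteq K_C$, conditions (R2) and (R1) give
$$\nu(x,\pi(S))=\nu(C,\pi^{-1}(\pi(S)))\geq\nu(C,S).$$
Now suppose $S\subseteq K_v$, the patterns $p$ and $q$ are closed at $v$, and $S+p+q\subseteq S$. Then
$$\nu(v,S)\leq\nu(v,S+p)\leq\nu(v,S+p+q)\leq\nu(v,S),$$
so $\nu(v,S)=\nu(v,S+p)$. Both sets are contained in $K_v$, so they are equal by Lemma~\ref{support}.
\end{proof}

\begin{prop}\label{rankingprop}
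Let $\bb{D}$ be a finite structure of bounded width with core $\bb{E}$. An instance, $\cc{I}$, of $\csp(\bb{E}^{\mathrm c})$ has a solution if and only if $\cc{I}^*$ has a solution.
\end{prop}

\begin{proof}
One direction is Lemma~\ref{indicator}. For the other, the polymorphism algebra of $\bb{E}^{\mathrm c}$ is idempotent, and it generates an $\mathrm{SD}(\wedge)$ variety by Theorem~\ref{widththm}. The relations of $\bb{E}^{\mathrm c}$ are subuniverses of its powers. Given a ranking, Lemmas~\ref{rankingsystem} and~\ref{closurelem} provide a solution.
\end{proof}

Polymorphisms appear only in the proof of this proposition. The instance $\cc{I}^*$ is constructed without them.

\section{Order constraints}\label{ordersection}

We now solve $\csp(\bb{O})$. For an instance, $\cc{J}$, let $G(\cc{J})$ be the least digraph on its variables with the following two properties.
\begin{enumerate}
\item[(G1)] Each constraint $u\leq v$ gives an edge $u\to v$.
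\item[(G2)] If $H(x,y,u,v)$ is a constraint and $x$ and $y$ are in the same strong component, then $u\to v$ is an edge.
\end{enumerate}
The next lemma is the familiar criterion for ORD-Horn formulas (compare \cite{nb}).

\begin{lem}\label{graphlem}
The instance $\cc{J}$ has a solution if and only if no constraint $x\neq y$ has $x$ and $y$ in the same strong component of $G(\cc{J})$.
\end{lem}

\begin{proof}
Let $\nu$ be a solution. The digraph of all pairs $(u,v)$ with $\nu(u)\leq\nu(v)$ satisfies (G1) and (G2), so it contains $G(\cc{J})$. Hence $\nu$ is constant on the strong components of $G(\cc{J})$, and the condition is necessary.

Conversely, number the strong components by distinct integers in a topological order, and give each variable the number of its component. Then $\nu(u)\leq\nu(v)$ along every edge, and two variables get the same number only if they are in the same component. So (G1) and (G2) ensure that the constraints using $\leq$ and $H$ hold, and the condition of the lemma ensures that those using $\neq$ hold.
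\end{proof}

Which edges are added to $G(\cc{J})$ depends on the components already formed, so recomputing the components after each change could take quadratic time. We avoid this with the following result.

\begin{thm}[Chen, Kyng, Liu, Meierhans and Probst Gutenberg \cite{cklmp}]\label{sccthm}
There is a deterministic algorithm which starts from a digraph with at most $N$ vertices and no edges, receives at most $N$ edges one at a time, and explicitly maintains the partition into strong components in total time $N^{1+o(1)}$.
\end{thm}

In particular, after each insertion we learn which components have merged. A merger of several components will be treated as a sequence of mergers of two. Because the algorithm is deterministic, each edge may depend on its earlier answers.

We say that the constraints $H(x,y,u,v)$ and $x\neq y$ \emph{watch} the variables $x$ and $y$. Algorithm~\ref{orderalg} keeps a queue of edges, a label for each variable identifying its component, and a list for each variable of the constraints that watch it. Initially all labels are different. To \emph{fire} $H(x,y,u,v)$ is to put $u\to v$ in the queue, and to fire $x\neq y$ is to record a failure.

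\begin{algorithm}
\caption{Process the next constraint of an instance of $\csp(\bb{O})$.}\label{orderalg}
\begin{algorithmic}[1]
\State {\bf Input}: A constraint, $C$
\If {$C$ is $u\leq v$}
\State Put $u\to v$ in the queue
\ElsIf {the variables watched by $C$ have the same label}
\State Fire $C$
\Else
\State Add $C$ to the lists of the two variables it watches
\EndIf
\While {the queue is not empty}
\State Remove an edge and insert it using Theorem~\ref{sccthm}
\For {each resulting merger of components $U$ and $W$, $|U|\leq|W|$}
\State Give every variable in $U$ the label of $W$
\For {each unfired $C'$ in the list of a variable in $U$}
\If {the variables watched by $C'$ have the same label}
\State Fire $C'$
\EndIf
\EndFor
\EndFor
\EndWhile
\State {\bf Output}: NO if a failure has ever been recorded, and YES otherwise
\end{algorithmic}
\end{algorithm}

\begin{prop}\label{orderprop}
The online version of $\csp(\bb{O})$ can be solved deterministically in almost linear total time.
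\end{prop}

\begin{proof}
Suppose first that a bound, $N$, on the final size of the instance is given. Reserve $N$ vertices for the variables, and run Algorithm~\ref{orderalg} on each constraint.

Two different labels become equal only when one of the two variables is relabelled, and its list is inspected at that time. Therefore a constraint is fired exactly when its watched variables are first in the same component, or on arrival if they already are. By induction, every inserted edge belongs to $G(\cc{J})$, where $\cc{J}$ is the current instance. When the queue is empty, the inserted edges satisfy (G1) and (G2), so they are all of $G(\cc{J})$. The output is correct by Lemma~\ref{graphlem}.

Each constraint puts at most one edge in the queue, so the insertions take time $N^{1+o(1)}$. Whenever a variable is relabelled, the size of its component at least doubles. Its list is therefore inspected at most $\log_2N$ times. The lists have total length at most $2N$, so the remaining work is $O(N\log N)$.

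If no bound is given, we start with $N=2$. Each time the bound is exceeded, we double it and process the input again from the beginning. The total time is still almost linear.
\end{proof}

\section{A proof of Theorem~\ref{mainthm}}\label{mainsection}

Throughout this section, $\bb{D}$ is a finite structure of bounded width and $\bb{E}$ is its core.

\begin{proof}[Proof of Theorem~\ref{mainthm}~(2)]
We give an online algorithm for $\csp(\bb{E}^{\mathrm c})$, which includes $\csp(\bb{D})$ once each relation is restricted to $E$. When a variable or constraint of $\cc{I}$ arrives, pass the corresponding variables and constraints of $\cc{I}^*$ to the algorithm of Proposition~\ref{orderprop}, and repeat its latest answer. The answers are correct by Proposition~\ref{rankingprop}. The size of $\cc{I}^*$ is at most a constant times that of $\cc{I}$, so the total time is almost linear.
\end{proof}

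To find a solution, we would like to fix the variables one after another. The difficulty is that the online algorithm has only a bound on its \emph{total} time. A single attempt to fix a variable may be expensive, and if we undo an attempt, its cost is no longer covered by that bound. We deal with this by trying all values at once and keeping the first attempt that succeeds.

\begin{proof}[Proof of Theorem~\ref{mainthm}~(1)]
Let $\cc{I}$ have size $m$ and variables $x_1,\dots,x_n$. Let $\mathsf{A}$ be the online algorithm for $\csp(\bb{E}^{\mathrm c})$ just described. There is a bound, $T=m^{1+o(1)}$, on the number of instructions that $\mathsf{A}$ executes on any input sequence of length at most $2m$. Give $\cc{I}$ to $\mathsf{A}$. If the answer is NO, we report that there is no solution.

Otherwise, we proceed in $n$ stages. At the start of stage $i$, the memory of $\mathsf{A}$ is exactly what it would be after receiving $\cc{I}$ followed by constraints
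$$(x_1,\{a_1\}),\dots,(x_{i-1},\{a_{i-1}\}),$$
and the instance received so far has a solution.

For each $a\in E$, start a simulation of $\mathsf{A}$ from this memory state with $(x_i,\{a\})$ as the next constraint. A simulation does not alter the shared memory. It records its writes in a private balanced search tree, which it consults before reading the shared memory. One simulated instruction thus takes time $O(\log T)$. Advance the simulations in rounds, by one instruction each per round, and discard any that answers NO.

The current instance has a solution, so some simulation will answer YES. As soon as one does, let $a_i$ be its value, copy its writes into the shared memory, and abandon the others. This establishes the conditions for stage $i+1$. After stage $n$, the instance with all $n$ extra constraints has a solution, and so $x_i\mapsto a_i$ is a solution to $\cc{I}$.

Let $t_i$ be the number of instructions executed by the simulation kept in stage $i$. That stage lasts $t_i$ rounds, so it takes time $O(|E|\,t_i\log T)$, including the copying. The simulations that were kept form a single run of the deterministic algorithm $\mathsf{A}$ on a sequence of length $m+n\leq2m$. Hence $t_1+\dots+t_n\leq T$. The total time is $O(|E|\,T\log T)=m^{1+o(1)}$.
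\end{proof}

\section{A proof of Theorem~\ref{orderthm}}\label{ppsection}

\begin{proof}[Proof of Theorem~\ref{orderthm}]
Suppose $\bb{D}$ has bounded width, and let $\bb{E}$ be its core. We define a structure, $\bb{S}$, of the same type, whose elements are the functions from the power set of $E$ to $\bb{Q}$. For an $r$-ary relation, $R$, of $\bb{E}$, consider the instance with distinct variables $x_1,\dots,x_r$ and the single constraint $((x_1,\dots,x_r),R)$. Put $(\nu_1,\dots,\nu_r)$ in the corresponding relation of $\bb{S}$ if this instance has a ranking, $\nu$, with $\nu(x_i,S)=\nu_i(S)$ for all $i$ and $S$. By Definition~\ref{rankingdfn}, $\bb{S}$ is a pp-power of $\bb{O}$.

Send $a\in E$ to the function that is $1$ on the sets containing $a$ and $0$ on the others. By the proof of Lemma~\ref{indicator}, this is a homomorphism from $\bb{E}$ to $\bb{S}$.

In the other direction, regard a finite substructure of $\bb{S}$ as an instance, $\cc{I}$, of $\csp(\bb{E})$. Variables that occur in no constraint may be ignored. Each remaining variable is itself a function that ranks the literals at its site, and the definition of $\bb{S}$ supplies compatible ranks at each constraint. Every condition in Definition~\ref{rankingdfn} concerns a single site or a single link, so together these form a ranking of $\cc{I}$. By Proposition~\ref{rankingprop}, $\cc{I}$ has a solution. Thus every finite substructure of $\bb{S}$ maps to $\bb{E}$. Since $E$ is finite, compactness gives a homomorphism from $\bb{S}$ to $\bb{E}$. It follows that $\bb{O}$ pp-constructs $\bb{D}$.

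For the converse, Lemma~\ref{graphlem} shows that the unsatisfiable instances of $\csp(\bb{O})$ are definable in Datalog. The program has one binary predicate, for reachability in $G(\cc{J})$, with rules expressing reflexivity, transitivity, (G1) and (G2). It derives its goal when the two sides of a constraint $x\neq y$ reach each other. Definability in Datalog is preserved by pp-constructions, whether or not the structures are finite (see \cite{abd} and \cite[Chapter~8]{bodirsky}). So any finite structure pp-constructible from $\bb{O}$ has bounded width.
\end{proof}

\section{A proof of Corollary~\ref{maincor}}\label{corsection}

The first statement follows from Theorem~\ref{mainthm} and the next lemma, which is a standard consequence of Theorem~\ref{widththm}.

\begin{lem}\label{hardlem}
If a finite structure, $\bb{D}$, does not have bounded width, then for some prime, $p$, the solvability of linear equations modulo $p$ reduces to $\csp(\bb{D})$ in linear time.
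\end{lem}

\begin{proof}
By Theorem~\ref{widththm}, $\bb{D}$ pp-constructs some $\bb{L}_p$, so $\csp(\bb{L}_p)$ reduces to $\csp(\bb{D})$ in linear time. It remains to express a system of equations modulo $p$ in $\bb{L}_p$. The constant $0$ is defined by $z+z=z$, and the other constants and all scalar multiples are obtained by fewer than $p$ additions. Introducing a variable for each partial sum, we express an equation having $k$ nonzero coefficients by $O(k+1)$ constraints.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Only (2) remains. The algebraic step is a finite version of the preservation of $\mathrm{SD}(\wedge)$ by Maltsev products, for which see \cite{fm}. By (1), a finite idempotent algebra is tractable in almost linear time exactly when it generates an $\mathrm{SD}(\wedge)$ variety. Let $\alg{D}$ be a finite member of $\cc{A}\vee\cc{B}$ or $\cc{A}\circ\cc{B}$, and let $\alg{S}$ be a strictly simple homomorphic image of a subalgebra of $\alg{D}$. By Lemma~\ref{factors}, it is enough to show that $\alg{S}$ belongs to $\cc{A}$ or to $\cc{B}$.

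A product of a member of $\cc{A}$ and a member of $\cc{B}$ lies in $\cc{A}\circ\cc{B}$, and every member of $\cc{A}\vee\cc{B}$ is a homomorphic image of a subalgebra of such a product. So in either case there is a surjective homomorphism $h:\alg{C}\to\alg{S}$ with $\alg{C}\in\cc{A}\circ\cc{B}$. Let $\theta$ be a congruence on $\alg{C}$ whose classes are in $\cc{A}$ and whose quotient is in $\cc{B}$. If $h$ is constant on every $\theta$-class, then $\alg{S}\in\cc{B}$. Otherwise, the image of some class is a subuniverse of $\alg{S}$ with at least two elements. It is then all of $S$, and $\alg{S}\in\cc{A}$.
\end{proof}

\section{Concluding remarks}\label{remarks}

Our algorithm does not compute the set of values that each variable takes in some solution, and it does not enforce singleton arc consistency. A standard example shows why this matters, already for $2$-SAT. Given a simple graph, take boolean variables $a_u,b_u,c_u$ for each vertex, $u$. For every ordered pair $(u,v)$ of adjacent vertices, take the clauses
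$$a_u\Rightarrow b_v,\qquad b_u\Rightarrow c_v,\qquad c_u\Rightarrow\neg a_v.$$
If $u$ lies on a triangle, then propagation from $a_u=1$ reaches a contradiction. If it does not, then making $a_u$ true, making true the variables that this forces, and making all others false gives a solution. So an almost linear time procedure for singleton arc consistency would detect triangles in almost linear time. Rankings avoid this obstacle because they act only on cycles of implications. They need not notice that a literal implies its own negation.

The factor $m^{o(1)}$ comes from Theorem~\ref{sccthm}. Everything else in the algorithm costs only logarithmic factors, so any improvement to that theorem carries over. Using the elementary algorithm of \cite{hkmst} in its place gives time $O(m^{3/2})$ for the decision problem, which is already an improvement on $O(nm)$ for sparse instances.

Beyond bounded width, much less is known about running times. For recent work on algebras with a Maltsev operation, see \cite{lagerkvist}. We end with three questions.

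\begin{probs}\hspace{1cm}
\begin{enumerate}
\item Can every CSP of bounded width be solved in time $O(m)$, or in time $m\log^{O(1)}m$?
\item Suppose linear equations could be solved in almost linear time over every fixed finite ring. Would every tractable CSP over a finite structure then be solvable in almost linear time? The algebras of \cite{payne} are a natural first case.
\item Does Proposition~\ref{rankingprop} extend to promise CSPs of bounded width, where Theorem~\ref{kozikthm} is not available?
\end{enumerate}
\end{probs}

\end{document}
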